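\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\def\PP{{\mathbb{P}}}
\def\KK{{\mathbb{K}}}
\def\CC{{\mathbb{C}}}
\def\FF{{\mathbb{F}}}
\def\Zc{{\mathcal{Z}}}
\def\eps{\varepsilon}

\begin{document}

\begin{frontmatter}

\title{On the maximal number of reducible curves in a pencil of algebraic plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in characteristic zero and for every sufficiently large $d$, the maximal number of reducible curves in a pencil of plane curves of degree $d$ whose general member is irreducible. This number is $3(d-1)$, the value reached by an example of Ruppert. No hypothesis is made on the base points or on the singularities of the curves. In an extremal pencil the general member is smooth and the reducible members contain the lines of an arrangement with Hirzebruch's property. We also show that the total order of reducibility does not obey the same bound.
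\end{abstract}

\begin{keyword}
Pencil of algebraic curves \sep spectrum of a rational function \sep Hodge index theorem \sep line arrangement
\end{keyword}

\end{frontmatter}

\section*{Introduction}

How many members of a pencil of plane curves of degree $d$ can be reducible, if the general member is not? This paper gives the exact answer when the characteristic is zero and $d$ is large.

\medskip

Let $\KK$ be an algebraically closed field of characteristic zero and let $r=f/g\in\KK(X,Y)$ be a reduced fraction of degree $d=\max(\deg f,\deg g)\geq2$. The homogenizations of $f$ and $g$ in degree $d$ span a pencil of curves $C_t$, $t\in\PP^1$. Its general member is irreducible exactly when $r$ is non-composite, that is, not of the form $u\circ h$ with $u\in\KK(T)$ of degree at least $2$. In that case the \emph{spectrum}
$$\sigma(f,g)=\{t\in\PP^1 \mid C_t \textrm{ is reducible or non-reduced}\}$$
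is finite. The \emph{total order of reducibility} $\rho(f,g)$ is the sum over $t$ of the number of irreducible components of $C_t$ minus one.

\medskip

Bounds for the spectrum go back to Poincar\'e \cite{Po}. Ruppert \cite{Ru} proved that $|\sigma(f,g)|\leq d^2-1$ and constructed pencils with $3(d-1)$ reducible members. After Stein's work on polynomials \cite{St}, the bound $d^2-1$ was extended to $\rho(f,g)$ by Lorenzini \cite{Lo} and Vistoli \cite{Vi}; see also \cite{AHS,Bo}. Bus\'e and Ch\`eze \cite{BC} showed that it survives when the components are counted with multiplicities. The question of its optimality is raised in \cite{Vi,AHS,BC}. All the published bounds that we know for an arbitrary base locus are quadratic in $d$.

Much more is known when the pencil has $d^2$ distinct base points. The Milnor numbers of the singular members then add up to $3(d-1)^2$, and a reducible member accounts for at least $d-1$. The inequality $|\sigma(f,g)|\leq3(d-1)$ follows. It is stated by Cogolludo and Libgober \cite{CL}, who deduce it from an Euler characteristic estimate established for pencils that are transversal at their base points; see \cite{Su} for recent work in that setting. This argument breaks down in general. The components of a reducible member may meet almost exclusively at the base points, and its contribution may then drop to $1$.

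\medskip

Our main result, Theorem \ref{main}, is that
$$\max_{\deg r=d}|\sigma(f,g)|=3(d-1)\qquad\textrm{for all sufficiently large } d,$$
where $r$ runs over all non-composite rational functions. Ruppert's example is thus extremal. Moreover, equality forces the general member to be smooth and the reducible members to contain $3(d-1)$ lines, each meeting the others in exactly $d$ points. The same bound holds in any number of variables. It cannot be deduced from a bound for the total order of reducibility, since we exhibit pencils with $\rho(f,g)\geq 7d/2-6$.

The proof rests on a second result, Theorem \ref{large}: only $O(d\,a^{-1/3})$ reducible members have no component of degree at most $a$. It is obtained in Section \ref{sec:large} from the Hodge index theorem on the Galois closure of a generic projection. In Section \ref{sec:main}, the components of small degree are then counted with the help of Langer's inequality for line arrangements \cite{La} and of the preliminary results of Section \ref{sec:fib}.

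Euler characteristics have been used for this kind of problem in \cite{CL,Su,Yu}. Lemma \ref{base} is a form of the positivity of the height pairing of \cite{Sh}. Inequalities of a similar shape, in which a separating cut of a fibre counts inversely to its size, occur in the work of Moriwaki \cite{Mo} and Zhang \cite{Zh}.

We do not compute the degree from which our theorem holds, and we do not settle the smaller degrees. The optimal bound for $\rho(f,g)$ is not determined here either.

\subsection*{Notations}
By the Lefschetz principle we take $\KK=\CC$. Throughout, $r$ is non-composite and $\sigma=\sigma(f,g)$. We write $\chi$ for the topological Euler characteristic and $\mu$ for the total Milnor number of a reduced curve. On normal surfaces we use Mumford's intersection numbers \cite{Mu}. They satisfy the projection formula and the Hodge index theorem. For two curves without common component they are sums of non-negative local terms.

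\section{The fibration attached to a pencil}\label{sec:fib}

Let $\pi:S\to\PP^2$ be the blow-up of the base points $p_1,\dots,p_N$ of the pencil, infinitely near ones included, and let $m_j\geq1$ be the multiplicity of the general member at $p_j$. Denote by $H$ and $E_j$ the total transforms of a line and of $p_j$, and by $K$ the canonical class. The pencil becomes a fibration $\varphi:S\to\PP^1$ with connected fibres $F_t$ of class $F=dH-\sum m_jE_j$, and $\sum m_j^2=d^2$. Set
$$R=\sum E_j\equiv K+3H,\qquad n=\sum m_j,\qquad \nu=\frac nd,$$
$$P=\sum(m_j-1),\qquad Q=\sum(m_j-1)^2 .$$
An irreducible curve contracted by $\pi$ is called \emph{exceptional}, and \emph{dicritical} if moreover it lies in no fibre of $\varphi$. An exceptional $(-1)$-curve is one of the $E_j$, so it is dicritical. Hence an exceptional curve $C$ contained in a fibre satisfies $C^2\leq-2$ and $K\cdot C\geq0$.

The integer $\eps_t=\chi(F_t)-\chi(F)$ is non-negative, and it vanishes only if $F_t$ is smooth or a multiple of a smooth elliptic curve \cite[III.11]{BHPV}. As $\chi(S)=N+3$ and $\chi(F)=3d-n$, we have
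\begin{equation}\label{euler}
\sum_t\eps_t=2n+N-6d+3=3(d-1)^2-3Q-4P .
\end{equation}
In particular $\sum\eps_t\leq3n$.

\medskip

For each $t\in\sigma$ we select one irreducible component of $C_t$ and call $A_t\subset S$ its strict transform. If $C_t$ is reduced, we take a component of minimal degree. Otherwise we take a multiple component, with $K\cdot A_t<0$ if this is possible. Put
$$a_t=H\cdot A_t\leq \frac d2,\qquad a_{t,j}=E_j\cdot A_t,\qquad \delta_t=-A_t^2,\qquad \kappa_t=R\cdot A_t=\sum_ja_{t,j}.$$
For $t\neq t'$ we have
\begin{equation}\label{rel}
\sum_ja_{t,j}m_j=a_td,\qquad \sum_ja_{t,j}a_{t',j}=a_ta_{t'},\qquad \sum_ja_{t,j}^2=a_t^2+\delta_t,
\end{equation}
and adjunction gives
\begin{equation}\label{adj}
\kappa_t=\delta_t+2p_a(A_t)-2+3a_t,\qquad\textrm{so that}\qquad \delta_t+1\leq\kappa_t\leq\delta_t+a_t^2 .
\end{equation}

By the Hodge index theorem, the intersection form is negative semi-definite on $F^\perp$. The $A_t$ are pairwise orthogonal elements of this space, so Bessel's inequality yields
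\begin{equation}\label{bessel}
\sum_{t\in\sigma}\frac{(U\cdot A_t)^2}{\delta_t}\leq-U^2\qquad\textrm{whenever } U\cdot F=0 .
\end{equation}
If $\delta_t=0$ then $U\cdot A_t=0$, and the corresponding term is read as $0$. The same inequality holds on any normal projective surface fibred over a curve, for divisors supported on distinct fibres. Taking $U=R-\nu H$ and $U=E_j-\frac{m_j}dH$, we get
\begin{equation}\label{besR}
\sum_{t\in\sigma}\frac{(a_t\nu-\kappa_t)^2}{\delta_t}\leq N-\nu^2=Q-(d-\nu)^2,
\end{equation}
\begin{equation}\label{besE}
\sum_{t\in\sigma}\frac{(a_{t,j}-a_tm_j/d)^2}{\delta_t}\leq1-\frac{m_j^2}{d^2}.
\end{equation}

We first compare $\delta_t$ with $\eps_t$.

\begin{Lem}\label{local}
For all $t\in\sigma$ we have
$$\delta_t\leq\tfrac43\,\eps_t\qquad\textrm{and}\qquad\delta_t\leq\eps_t+(a_t-1)(a_t-2).$$
If $C_t$ is reduced, then also $\mu((F_t)_{\rm red})\leq\eps_t$.
\end{Lem}

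\begin{proof}
Drop the index $t$. If $A$ is a multiple component with $K\cdot A<0$, then $\delta\leq1$ by adjunction, and $\eps\geq1$ when $\delta=1$. We exclude this case from now on.

Write $F_t=\sum n_iG_i$ with $G_1=A$, and let $G=\sum G_i$. By our choice of $A$, we have $(n_i-1)K\cdot G_i\geq0$ for all $i$. From $\chi(G)=-(K+G)\cdot G+\mu(G)$ we get
$$\eps=K\cdot(F_t-G)-G^2+\mu(G),$$
which proves the last assertion. Now
$$-G^2=\sum_{i<k}\Big(\frac{n_i}{n_k}+\frac{n_k}{n_i}-2\Big)G_i\cdot G_k,\qquad \mu(G)\geq\sum_{i<k}G_i\cdot G_k .$$
Therefore
$$\eps\geq(n_1-1)K\cdot A+\sum_{i<k}w_{ik}\,G_i\cdot G_k,\qquad w_{ik}=\frac{n_i}{n_k}+\frac{n_k}{n_i}-1\geq1 .$$
We have $\delta=\sum_{k>1}(n_k/n_1)A\cdot G_k$, and $u+u^{-1}-1\geq\frac34u$ for $u>0$. Hence $\eps\geq(n_1-1)K\cdot A+\frac34\delta$, and the first inequality follows. If $n_1\geq2$, then $K\cdot A\geq\max(0,\delta-2)$, and since $\eps$ is an integer we obtain $\eps\geq\delta$.

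It remains to prove the second inequality when $C_t$ is reduced. Then $w_{1k}=n_k$ if $G_k$ is not exceptional, and $w_{1k}\geq n_k-1$ if it is. So $\delta-\sum_{k>1} w_{1k}A\cdot G_k$ is at most the sum of the $A\cdot G_k$ over the exceptional $G_k$. The curves $G_k$ lying over a point $p\in\PP^2$ contribute at most the multiplicity of $\pi(A)$ at $p$. The singular points of $\pi(A)$ thus contribute at most $(a-1)(a-2)$ in all. A smooth point contributes at most $1$, through a curve $G_k$ with $A\cdot G_k=1$. As $G_k^2\leq-2$ and $G_k\cdot F_t=0$, this curve meets another component $G_l\neq A$. The term $w_{kl}G_k\cdot G_l\geq1$ compensates for the contribution, and distinct points give distinct terms.
\end{proof}

The next lemma deals with lines. We use Langer's inequality \cite[Proposition 11.3.1]{La}: \emph{given $s$ distinct lines in $\PP^2$ such that no point lies on more than $2s/3$ of them, the number of incidences between the lines and their intersection points is at least $s^2/3+s$.}

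\begin{Lem}\label{lines}
Assume that $m_j\leq d/2$ for all $j$, and let $\Sigma_1\subset\sigma$ be a set of $s$ values with $a_t=1$. Then $\sum_{t\in\Sigma_1}\delta_t\geq s^2/3$. If equality holds and all $m_j<d/2$, then each of the $s$ lines meets the others in exactly $\delta_t+1$ points.
\end{Lem}

\begin{proof}
The lines meet only at base points, and the line indexed by $t$ contains $\kappa_t=\delta_t+1$ base points, infinitely near ones included. If no point lies on more than $2s/3$ of the lines, both claims follow from Langer's inequality.

Otherwise some base point $p_j$ lies on $\theta s$ lines, with $\theta>2/3$. Put $u=m_j/d\leq1/2$. By \eqref{besE} and the Cauchy--Schwarz inequality,
$$(1-u^2)\sum_{\Sigma_1}\delta_t\geq s^2\big(\theta(1-u)+(1-\theta)u\big)^2\geq\frac{s^2}9(2-u)^2 .$$
We conclude with the identity $(2-u)^2=3(1-u^2)+(1-2u)^2$, which also shows that the inequality is strict if $u<1/2$.
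\end{proof}

Finally, components with bounded invariants cannot account for $3(d-1)$ members.

\begin{Lem}\label{bounded}
For every integer $M\geq1$ there is a constant $c_M$ such that at most $2d+c_M$ values $t\in\sigma$ satisfy both $a_t\leq M$ and $\delta_t\leq M$.
\end{Lem}

\begin{proof}
We may assume $d>M$. Let $\Sigma$ be the set of these values and let $J=\{j\mid m_j\geq d/(2M)\}$, so that $|J|\leq4M^2$. By \eqref{besE}, for each $j\notin J$ at most $4M$ values $t\in\Sigma$ have $a_{t,j}\neq0$.

If $|\Sigma|$ exceeds a constant depending on $M$, two distinct values $t_1,t_2\in\Sigma$ have the same $a_t$ and the same $a_{t,j}$ for all $j\in J$. Let $h$ be the quotient of the equations of $\pi(A_{t_1})$ and $\pi(A_{t_2})$. Its divisor on $S$ is
$$A_{t_1}-A_{t_2}+\sum_{j\notin J}(a_{t_1,j}-a_{t_2,j})E_j ,$$
and by \eqref{rel} the sum has at most $2(M^2+M)$ nonzero terms. So, apart from a bounded number of $t\in\Sigma$, the curve $A_t$ misses the support of this divisor, and $h$ is constant on it.

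Such a curve lies in the zero locus of the Jacobian of $r$ and $h$, whose numerator in a general affine chart has degree at most $2d+2M$. This Jacobian is nonzero, since otherwise $h$ would be constant on the general member of the pencil, which is irreducible of degree $d>M$.
\end{proof}

\section{Reducible curves without a component of small degree}\label{sec:large}

In this section we show that $a_t$ is rarely large. We need two more inequalities of the type \eqref{bessel}, both obtained on coverings of $S$. Denote by $\sigma_0$ the set of those $t\in\sigma$ for which $C_t$ is reduced; for these values $\delta_t>0$.

\begin{Lem}\label{base}
We have $\sum_{t\in\sigma_0}a_t/\delta_t\leq8d$ and $\sum_{t\in\sigma\setminus\sigma_0}a_t\leq2d-2$.
\end{Lem}

\begin{proof}
Let $\ell\subset S$ be the preimage of a general line. The map $\varphi|_\ell$ has degree $d$, and its ramification divisor has degree $2d-2$. This gives the second inequality.

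Let $S_\ell$ be the normalization of $S\times_{\PP^1}\ell$. It is fibred over $\ell$, it has a diagonal section $D$, and the projection $q:S_\ell\to S$ is finite of degree $d$. Write $q^*\ell=D+D'$, and let $w\in\ell$ be a point where $\varphi|_\ell$ has ramification index $k$. If $\varphi$ is a submersion at $w$, then $S_\ell$ is smooth at the corresponding point of $D$, and $D'$ meets $D$ there with multiplicity $k-1$. Otherwise $\ell$ crosses a multiple component transversally at $w$. Then $q$ is \'etale at that point of $D$, and $D'$ does not pass through it. Hence $D^2=1-D\cdot D'\geq3-2d$. The class $U=D-\frac1dq^*H$ is orthogonal to the fibres, and $U^2=D^2-\frac1d\geq-2d$.

For $t\in\sigma_0$ the map $\varphi|_\ell$ is unramified over $t$. The fibre of $S_\ell$ over each of the $a_t$ points of $\ell\cap A_t$ therefore contains a copy of $A_t$. This copy has self-intersection $-\delta_t$, and its product with $U$ is $1-a_t/d\geq\frac12$. Bessel's inequality on $S_\ell$ gives $\sum a_t/(4\delta_t)\leq2d$.
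\end{proof}

The lemma is efficient when $\nu$ is small. For large $\nu$ we consider instead the pairs of points of a member of the pencil that are aligned with a fixed point.

\begin{Prop}\label{galois}
For $t\in\sigma_0$, put $\alpha_t=a_t/d$ and
$$\gamma_t=\frac{1+\alpha_t^2}2\,\kappa_t-\alpha_t^2n-\big(a_t+\delta_t+2\eps_t+a_t\sqrt{2\eps_t}\big).$$
Then
$$\sum_{t\in\sigma_0,\ \gamma_t>0}\frac{\gamma_t^2}{a_t\delta_t}\leq6n .$$
\end{Prop}

\begin{proof}
\emph{The covering.} Choose a general point $o\in\PP^2$, and let $\FF_1$ and $S'$ be the blow-ups of $\PP^2$ and $S$ at $o$. Let $x$ be the projection from $o$ and $L$ the class of its fibres. The morphism $(x,\varphi):S'\to\PP^1\times\PP^1$ has degree $d$. It contracts exactly the exceptional curves of $\pi$ that lie in fibres of $\varphi$. Let $S'\to\bar S\to\PP^1\times\PP^1$ be its Stein factorization. The surface $\bar S$ still maps to $\FF_1$, and a bar will denote the image of a divisor in $\bar S$.

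Let $\Zc$ be the normalization of $\PP^1\times\PP^1$ in the Galois closure of this covering, with its conjugate projections $q_1,\dots,q_d:\Zc\to\bar S$. The Galois group is the full symmetric group. Indeed, it contains the monodromy group of a general projection of an irreducible member of the pencil, to which the uniform position theorem applies \cite[III.1]{ACGH}. For families $U=(U_{ik})$ and $U'=(U'_{ik})$ of divisors on $\Zc$, indexed by the ordered pairs $i\neq k$, set
$$\langle U,U'\rangle=\frac1{d!}\sum_{i\neq k}U_{ik}\cdot U'_{ik}.$$
We regard $L$ and $F$ as constant families, so that $\langle L,F\rangle=d(d-1)$. Note also that $\frac1{d!}\sum_iq_i^*D\cdot q_i^*D'=D\cdot D'$ for divisors $D,D'$ on $\bar S$.

\medskip

\emph{The ramification divisor.} Write the ramification divisor of $\bar S$ over $\PP^1\times\PP^1$ as $B+\bar V\equiv K_{\bar S}+2L+2F$, where $\bar V$ is the part contained in fibres of $x$. Here $V=\sum(b_E-1)E$, the sum running over the dicritical curves, and $b_E$ is the multiplicity of $E$ in its fibre of $x$. As $o$ is general, $b_E$ is the order along $E$ of the maximal ideal of $\pi(E)$. The Jacobian of $\pi$, whose divisor is $R$, then vanishes along $E$ to order at least $2b_E-1$. Hence $V\leq R/2$. We have
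\begin{equation}\label{ram}
\beta:=B\cdot F=n-d-V\cdot F\qquad\textrm{and}\qquad \bar R\cdot B\leq3n .
\end{equation}
Only the inequality needs a proof. The divisor $\bar R$ is contracted in $\FF_1$, and $K_{\bar S}-\bar R$ is pulled back from $\FF_1$. So $\bar R\cdot(B+\bar V)=\bar R^2+2n\leq2n$. Next, $K_{S'}$ is non-negative on the curves contracted in $\bar S$, so it is the pull-back of $K_{\bar S}$ minus an effective divisor supported on these curves. For $E$ dicritical this gives $\bar R\cdot\bar E=K_{\bar S}\cdot\bar E\geq K\cdot E\geq-1$. Therefore $-\bar R\cdot\bar V\leq V\cdot F\leq n$.

\medskip

\emph{The test divisors.} Let $D_{ik}\equiv q_i^*H+q_k^*H-L$ be the pull-back by $(q_i,q_k)$ of the diagonal of $\FF_1\times_{\PP^1}\FF_1$. Write $D_{ik}=\Gamma_{ik}+T_{ik}$, where $T_{ik}$ is the part contained in fibres of $x$. Over a general value of $x$ the surfaces $\bar S$ and $\FF_1$ coincide. Hence $q_i=q_k$ on $\Gamma_{ik}$, and the usual formula for the different gives
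\begin{equation}\label{diff}
\sum_{k\neq i}\Gamma_{ik}=q_i^*B .
\end{equation}

We claim that $T_{ik}\leq q_i^*\bar R$. Let $C$ be a component of $T_{ik}$. Near a general point of $q_i(C)$, choose analytic coordinates $(u,\tau)$ on $\bar S$, with $\tau$ pulled back by $\varphi$, and coordinates $(x,y)$ on $\FF_1$, such that
$$x=u^b,\qquad y=y_0(u)+u^h\eta(u,\tau),\qquad\partial_\tau\eta\neq0 .$$
Then $q_i(C)$ has coefficient $b-1+h\geq h$ in $\bar R$, and $(u,\eta)$ is another system of coordinates. Pull these functions back by $q_i$, and suppose that $\xi=(y\circ q_k-y\circ q_i)/u^h$ vanishes along $C$. Near a general point of $C$, the map to $\bar S$ with coordinates $(u,\eta+\xi)$ has the same image in $\FF_1$ as $q_k$, so it equals $q_k$. But $\tau\circ q_k=\tau\circ q_i$, and $\partial\tau/\partial\eta\neq0$. This forces $\xi=0$ and $q_i=q_k$, which is absurd. The claim follows.

In particular the components of $T_{ik}$ are contracted in $\FF_1\times\FF_1$, so $T_{ik}\cdot D_{ik}=T_{ik}\cdot L=0$. As $\Gamma_{ik}$ has no component in a fibre of $x$, we deduce from \eqref{diff} and \eqref{ram} that
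$$-\langle T,T\rangle=\langle T,\Gamma\rangle\leq\bar R\cdot B\leq3n .$$
We have $\langle T,F\rangle=d(d-1)-\beta$, and by symmetry $T_{ik}\cdot F$ does not depend on $(i,k)$. Hence each of the divisors
$$U_{ik}=T_{ik}-\Big(1-\frac\beta{d(d-1)}\Big)L$$
is orthogonal to $F$, and $-\langle U,U\rangle\leq3n$.

\medskip

\emph{The vertical divisors.} Fix $t\in\sigma_0$ and drop it from the notation. The fibre of $\bar S$ over $t$ is reduced, so the coverings are unramified at the generic point of $\PP^1\times\{t\}$, and the fibre of $\Zc$ is reduced too. Each component $C$ of the latter defines a set $I(C)=\{i\mid q_i(C)=\bar A\}$ with $a$ elements. Let $W_{ik}$ be the sum of the $C$ such that $i,k\in I(C)$.

At most $2(a-1)|I(C)\setminus I(C')|$ ordered pairs are contained in $I(C)$ and not in $I(C')$. Therefore
\begin{equation}\label{energy}
-\langle W,W\rangle\leq\frac{2a}{d!}\sum_{C\neq C'}|I(C)\setminus I(C')|\;C\cdot C'=-2a\bar A^2\leq2a\delta .
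\end{equation}
Since $o\notin C_t$, we have $\langle D,W\rangle=\langle L,W\rangle=a(a-1)$, and so
\begin{equation}\label{pairing}
-\langle U,W\rangle=\langle\Gamma,W\rangle-\frac{a(a-1)}{d(d-1)}\,\beta\geq\langle\Gamma,W\rangle-\alpha^2\beta .
\end{equation}

Let $A^\circ\subset A$ be the set of points where $F_t$ is smooth; there $S'\to\bar S$ is a local isomorphism. At a point of $\Gamma_{ik}$ sent into $A^\circ$ by $q_i$, the divisors $W_{ik}$ and $q_i^*\bar A$ coincide locally. Moreover $\Gamma_{ik}$ and $W_{ik}$ have no common component. By \eqref{diff}, $\langle\Gamma,W\rangle$ is thus at least the sum of the local intersection numbers of $B$ and $A$ on $A^\circ$. On $A^\circ$, the divisor $B+V$ cuts out the ramification divisor of $x|_A$. Let $v$ be the part of $V\cdot A$ supported on $A^\circ$. The Riemann--Hurwitz formula gives
$$\langle\Gamma,W\rangle\geq2p_g(A)-2+2a-\sum(e-1)-v ,$$
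where $e$ runs over the ramification indices of $x$ on the branches of $A$ centred outside $A^\circ$.

These branches are centred at singular points of $(F_t)_{\rm red}$. By Lemma \ref{local} there are at most $2\eps$ of them, and $p_a(A)-p_g(A)\leq\eps$. As $o$ is general, $e$ is the multiplicity of the corresponding plane branch, so $\sum(e-1)^2\leq a^2$ and $\sum(e-1)\leq a\sqrt{2\eps}$. With \eqref{adj} we find
$$\langle\Gamma,W\rangle\geq\kappa-v-\big(a+\delta+2\eps+a\sqrt{2\eps}\big).$$
Finally $v\leq V\cdot F$, so $\beta\leq n-v$ by \eqref{ram}, and $v\leq V\cdot A\leq\kappa/2$. Substituting in \eqref{pairing}, we obtain $-\langle U,W\rangle\geq\gamma$.

The form $\langle\ ,\,\rangle$ is negative semi-definite on the families whose members are orthogonal to $F$, and the families $W$ attached to distinct values of $t$ are orthogonal. Bessel's inequality and \eqref{energy} complete the proof.
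\end{proof}

We can now prove the main result of this section.

\begin{Thm}\label{large}
There is an absolute constant $c$ such that, for all $a\geq c$, at most $c\,d\,a^{-1/3}$ values $t\in\sigma$ satisfy $a_t>a$. In particular, at most $c\,d\,a^{-1/3}$ reducible members of the pencil have no component of degree at most $a$.
\end{Thm}

\begin{proof}
Put $\lambda=a^{1/3}$ and assume $\lambda\geq10^5$. By \eqref{euler}, at most $3d/\lambda$ values have $\eps_t>\lambda\nu$. By Lemma \ref{base}, at most $2d/a$ values outside $\sigma_0$ have $a_t>a$. It remains to count the $t\in\sigma_0$ with $a_t>a$ and $\eps_t\leq\lambda\nu$. For these, $\delta_t\leq2\lambda\nu$ by Lemma \ref{local}.

If $\nu\leq10^5\lambda$, Lemma \ref{base} bounds their number by $16\lambda\nu d/a=O(d/\lambda)$.

Suppose that $\nu>10^5\lambda$. A value with $\kappa_t<0.99\,a_t\nu$ contributes at least $10^{-4}a^2\nu/(2\lambda)$ to \eqref{besR}, whose right-hand side is at most $n=\nu d$. So there are $O(\lambda d/a^2)$ such values. For the other ones, we have
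$$\frac{a_t+\delta_t+2\eps_t+a_t\sqrt{2\eps_t}}{a_t\nu}\leq\frac1\nu+\frac4{\lambda^2}+\sqrt{\frac{2\lambda}\nu}\leq0.01 .$$
Since $\alpha_t\leq\frac12$, it follows that
$$\gamma_t\geq a_t\nu\big(0.495(1+\alpha_t^2)-\alpha_t-0.01\big)\geq a_t\nu/10 .$$
By Proposition \ref{galois}, their number is at most $1200\lambda d/a$.
\end{proof}

\section{The sharp bound for the spectrum}\label{sec:main}

\begin{Thm}\label{main}
There is an integer $d_0$ such that every non-composite reduced rational function $r=f/g\in\KK(X,Y)$ of degree $d\geq d_0$ satisfies
$$|\sigma(f,g)|\leq3(d-1).$$
If equality holds, then $C_t$ is smooth for all $t\notin\sigma(f,g)$, and one can choose a line in each $C_t$, $t\in\sigma(f,g)$, so that each of these lines meets the others in exactly $d$ points.
\end{Thm}

An arrangement of $3k$ lines, each meeting the others in $k+1$ points, is said to have Hirzebruch's property; see \cite{Pa}. Before giving the proof, let us check that the bound is reached for every $d\geq3$. Ruppert's net \cite{Ru} consists of the curves
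$$c_1X(Y^{d-1}-Z^{d-1})+c_2Y(Z^{d-1}-X^{d-1})+c_3Z(X^{d-1}-Y^{d-1})=0 .$$
If $\zeta^{d-1}=1$, such a curve contains the line $Y=\zeta Z$ as soon as $c_3=\zeta c_2$. Together with their cyclic permutations, these conditions define $3(d-1)$ distinct lines in the plane of parameters. A general pencil in the net therefore has at least $3(d-1)$ reducible members. It has no fixed component. It is non-composite because its general member is smooth at the base point $(0:0:1)$.

The extremal pencils are not all of this form. The same reasoning applies to the net spanned by $YZ(Y^{d-2}-Z^{d-2})$ and its cyclic permutations. The lines are then the three coordinate axes and the factors of $Y^{d-2}-Z^{d-2}$, $Z^{d-2}-X^{d-2}$ and $X^{d-2}-Y^{d-2}$.

\medskip

\noindent\emph{Proof of Theorem \ref{main}.} Consider a sequence of pencils with $d\to\infty$ and $|\sigma|\geq3(d-1)$. It suffices to prove that, for $d$ large in this sequence, equality holds and the pencil is as described. The symbols $O$ and $o$ refer to this sequence. Choose $\Sigma\subset\sigma$ with exactly $3(d-1)$ elements. Let $\Sigma_1$ and $\Sigma_2$ be its subsets defined by $a_t=1$ and $a_t\geq2$, of cardinalities $s_1$ and $s_2$.

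\medskip

\emph{Step 1: $\nu$ tends to infinity.} Suppose that $\nu$ is bounded along a subsequence. By Theorem \ref{large}, Lemma \ref{local} and \eqref{euler}, there is a constant $M$ such that $a_t\leq M$ and $\delta_t\leq M$ for all but $d/2$ values $t\in\sigma$. Lemma \ref{bounded} then gives $|\sigma|\leq 5d/2+O(1)$, a contradiction.

\medskip

By Theorem \ref{large} we can now fix $M$ such that $\Sigma'=\{t\in\Sigma\mid a_t\leq M\}$ has at least $2.999d-3$ elements. For $t\in\Sigma'$ we have $\kappa_t=\delta_t+O(1)$ by \eqref{adj}, and $\delta_t\leq\eps_t+O(1)$ by Lemma \ref{local}. Thus
\begin{equation}\label{sumdelta}
\sum_{\Sigma'}\delta_t\leq2n+N+O(d).
\end{equation}
In the next two steps we use the inequality
\begin{equation}\label{tangent}
y^2/\delta\geq2uy-u^2\delta .
\end{equation}

\emph{Step 2: all $m_j$ are at most $d/2$.} Otherwise some base point in the plane, say $p_1$, has $k=d-m_1<d/2$. Here $k\geq1$, since $r$ is non-composite. Put $n'=n-m_1$ and $\omega=n'/k$. Then $\omega\geq2(\nu-1)$ tends to infinity, and $n'\leq d^2-m_1^2=k(2d-k)$.

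Let $\Sigma_0\subset\Sigma'$ consist of the $t$ for which $\pi(A_t)$ is a line through $p_1$, and write $|\Sigma_0|=\theta(2d-k)$. For these values $\delta_t=\sum_{j\geq2}a_{t,j}\leq k$ by \eqref{rel}, and \eqref{besE} gives $\sum_{\Sigma_0}1/\delta_t\leq(2d-k)/k$. Hence $\theta\leq1$ and, by the Cauchy--Schwarz inequality,
$$\sum_{\Sigma_0}\delta_t\geq\theta^2k(2d-k)\geq\theta^2n' .$$

Apply \eqref{bessel} to $U=\sum_{j\geq2}E_j-\omega(H-E_1)$, for which $-U^2=N-1\leq n'$. If $t\in\Sigma_0$, then $U\cdot A_t=\delta_t$. If $t\in\Sigma'\setminus\Sigma_0$, then $(H-E_1)\cdot A_t\geq1$, so $-U\cdot A_t\geq\omega-\delta_t-O(1)$. In the latter case \eqref{tangent} with $u=\sqrt2-1$ gives
$$\delta_t+(U\cdot A_t)^2/\delta_t\geq2(\sqrt2-1)\omega-O(1).$$
The right-hand side of \eqref{sumdelta} is at most $3n'+O(d)$. Adding \eqref{bessel} and \eqref{sumdelta}, we get
$$2\theta^2n'+2(\sqrt2-1)\,\omega\,|\Sigma'\setminus\Sigma_0|\leq4n'+O(d).$$
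Consequently
$$|\Sigma'|\leq\theta(2d-k)+(1+\sqrt2)(2-\theta^2)k+o(d).$$
The main term is affine in $k$. It is at most $2d$ for $k=0$, and less than $2.89d$ for $k=d/2$, whatever $\theta\in[0,1]$ is. This contradicts the size of $\Sigma'$.

\medskip

\emph{Step 3: $s_2\leq0.7d$ and $\nu\geq0.58d$.} By Step 2 and Lemma \ref{lines},
$$\sum_{\Sigma_1}\delta_t\geq\frac{s_1^2}3\geq\frac8{3\sqrt3}\,s_1\nu-\frac{16}9\nu^2 .$$
Let $s_2'=|\Sigma_2\cap\Sigma'|$. For $t\in\Sigma_2\cap\Sigma'$ we have $a_t\nu-\kappa_t\geq2\nu-\delta_t-O(1)$. So \eqref{besR} and \eqref{tangent} with $u=1/4$ give
$$\sum_{\Sigma_2\cap\Sigma'}\delta_t\geq\frac{16}9\big(s_2'\nu-n+\nu^2\big)-O(d).$$
Add these two inequalities, compare with \eqref{sumdelta} and divide by $\nu$. This yields
$$\frac8{3\sqrt3}\,s_1+\frac{16}9\,s_2'\leq\frac{43}9\,d+o(d).$$
Since $s_1+s_2'\geq2.999d-3$, we find $s_2'\leq0.68d$, and so $s_2\leq0.7d$. Then $s_1\geq2.3d-3$, and $s_1^2/3\leq\sum\eps_t\leq3\nu d$ gives $\nu\geq0.58d$.

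\medskip

\emph{Step 4: an inequality without error of order $d$.} For $t\in\Sigma_2$ put $z_t=\kappa_t/a_t$. We first show that
\begin{equation}\label{cost}
\sum_{\Sigma_2}\eps_t\geq\sum_{\Sigma_2}(2z_t-4)-O(P/d).
\end{equation}
If $a_t=2$, then $\eps_t\geq\delta_t\geq2z_t-4$ by Lemma \ref{local} and \eqref{adj}. Suppose that $a_t\geq3$ and $\eps_t<2z_t-4$. Then $\delta_t<8z_t/3$, and \eqref{adj} gives $z_t<a_t+8z_t/(3a_t)$. Hence $z_t<9a_t$, and then $z_t<a_t+24\leq d/2+24$. By Step 3 we have $\nu-z_t\geq0.07d$, so the term of \eqref{besR} indexed by $t$ is at least a positive constant times $z_td^2$. The sum of these $z_t$ is therefore $O(Q/d^2)$. As $Q\leq dP$, this proves \eqref{cost}.

Next we bound $\sum z_t$ from below. Put $\Theta_j=\sum_{\Sigma_2}a_{t,j}/a_t$. By \eqref{rel},
$$\sum_j\Big(\Theta_j^2-\sum_{\Sigma_2}\frac{a_{t,j}}{a_t^2}\Big)=s_2(s_2-1)+\sum_{\Sigma_2}\sum_j\frac{a_{t,j}(a_{t,j}-1)}{a_t^2}\leq s_2^2 .$$
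The term of index $j$ on the left is non-negative, because the $a_{t,j}$ are non-negative integers. It is also at least $\Theta_j^2-\Theta_j/2$, because $a_t\geq2$. So it is at least $\max(\Theta_j-\frac12,0)^2$, and the Cauchy--Schwarz inequality gives
$$\sum_{\Sigma_2}(d-z_t)=\sum_j(m_j-1)\Theta_j\leq\frac P2+s_2\sqrt Q .$$
Together with \eqref{cost}, this shows that
$$\sum_{\Sigma_2}\eps_t\geq2s_2(d-2)-2s_2\sqrt Q-(1+o(1))P .$$
Set $\Delta=\sum_{\Sigma_1}\delta_t-s_1^2/3$, which is non-negative by Lemma \ref{lines}. We have $\eps_t\geq\delta_t$ on $\Sigma_1$, and $s_1=3(d-1)-s_2$. Substituting in \eqref{euler}, we arrive at
\begin{equation}\label{key}
\Delta+\frac13\big(3\sqrt Q-s_2\big)^2+(3-o(1))P\leq2s_2 .
\end{equation}

\emph{Step 5: $s_2=0$.} Suppose that $s_2\geq1$. By \eqref{key}, both $\Delta$ and $P$ are $O(s_2)$, and $3\sqrt Q\leq s_2+\sqrt{6s_2}$. In particular $\sqrt Q\leq0.24d$.

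Apply the Cauchy--Schwarz inequality to the terms of \eqref{besR} indexed by $\Sigma_1$, for which $\kappa_t=\delta_t+1$. After division by $s_1$, we get
$$\nu-1-\frac{s_1}3-\frac\Delta{s_1}\leq\sqrt{Q\Big(\frac13+\frac\Delta{s_1^2}\Big)} .$$
Since $d^2-n=Q+P$, we have $\nu-1-s_1/3=s_2/3-(Q+P)/d$. Therefore
\begin{equation}\label{last}
(1-o(1))\,\frac{s_2}3\leq\Big(\frac1{\sqrt3}+\frac{\sqrt Q}d+o(1)\Big)\sqrt Q .
\end{equation}
This gives first $s_2\leq2.5\sqrt Q$. So $3\sqrt Q-s_2\geq s_2/5$, and \eqref{key} shows that $s_2\leq150$ and that $Q$ is bounded. Now \eqref{last} improves to $\sqrt Q\geq0.577s_2$. As $P$ is an integer and $P\geq\sqrt Q$, inequality \eqref{key} becomes
$$0.178\,s_2^2+(3-o(1))\max(1,\,0.577s_2)\leq2s_2 .$$
This fails for $s_2=1$. It also fails for $s_2\geq2$, since $2\cdot0.178+3\cdot0.577>2$.

\medskip

\emph{Conclusion.} As $s_2=0$, inequality \eqref{key} gives $P=\Delta=0$. Thus all $m_j$ equal $1$, the fibres have arithmetic genus $\binom{d-1}2\geq2$, and $\sum_{\Sigma}\eps_t\geq s_1^2/3=3(d-1)^2$. By \eqref{euler}, $\eps_t=0$ for every $t\notin\Sigma$. For such a $t$ the fibre $F_t$ is smooth of genus $\binom{d-1}2$, so $C_t$ is smooth. Hence $\sigma=\Sigma$. Finally $\delta_t+1=\kappa_t=d$ for $t\in\Sigma$, and the assertion on the lines is the equality case of Lemma \ref{lines}.
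\hfill$\Box$

\medskip

The theorem extends to several variables by Bertini's theorem.

\begin{Cor}
For $d\geq \max(d_0,3)$ and $k\geq2$, the maximal number of reducible members in a pencil of hypersurfaces of degree $d$ in $\PP^k$ with integral general member is $3(d-1)$.
\end{Cor}

\begin{proof}
The restriction of the pencil to a general plane has no fixed component, its general member is integral, and reducible members remain reducible. So Theorem \ref{main} applies. The cones over Ruppert's pencil reach the bound.
\end{proof}

We end by showing that $|\sigma(f,g)|$ cannot be replaced with $\rho(f,g)$ in Theorem \ref{main}.

\begin{Prop}
For every square $d=k^2\geq4$ there is a non-composite rational function of degree $d$ with $\rho(f,g)\geq7d/2-6$.
\end{Prop}

\begin{proof}
Let $u:\mathcal E\to\PP^1$ be the double cover branched over the fourth roots of unity. Choose the origin of the elliptic curve $\mathcal E$ so that $u$ is even. Let $\psi$ be the Latt\`es map of degree $d$ defined by $\psi(u(z))=u(kz)$; its critical values are fourth roots of unity. Identify $\PP^2$ with the symmetric square of $\PP^1$ and put $r(\{x,y\})=\psi(x)\psi(y)$, which has degree $d$.

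For $t\neq0,\infty$, the pull-back of $C_t$ to $\PP^1\times\PP^1$ is the curve $\psi(y)=t/\psi(x)$. It is reduced and connected. It is smooth when $t^4\neq1$, because $\psi$ and $t/\psi$ then have no common critical value. So $r$ is non-composite. Each of $C_0$ and $C_\infty$ consists of $d$ distinct lines.

If $t^4=1$, the involution $w\mapsto t/w$ permutes the branch points of $u$, so it lifts to an automorphism $z\mapsto\zeta z+z_0$ of $\mathcal E$. Then $C_t$ is the union of the curves parametrized by
$$z\mapsto\{u(z),\,u(\zeta z+z_1)\},\qquad kz_1=z_0,$$
which have degree at most $4$. For $t=\pm i$ the involution acts on the branch points as a double transposition, so we can take $\zeta=1$. The parametrization is then invariant under $z\mapsto-z-z_1$, and the degree is at most $2$. Altogether
$$\rho(f,g)\geq2(d-1)+2\Big(\frac d2-1\Big)+2\Big(\frac d4-1\Big)=\frac{7d}2-6 .\qedhere$$
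\end{proof}

\end{document}
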